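\documentclass{amsart}
\usepackage{amssymb,amsfonts,mathtools}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fj}{\mathfrak j}
\newcommand{\R}{\mathbb R}
\newcommand{\hv}{h_{\mathrm{vol}}(X)}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lie}{Lie}

\title[The sharp threshold for Zariski density]{The sharp critical exponent threshold for Zariski density and for finite covolume}
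\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a connected real semisimple linear algebraic group with no compact factors. We determine the largest critical exponent $\delta_*(G)$ of a discrete subgroup of $G$ that is not Zariski dense. We show that this value is attained, and we compute it for every $G$. This is the optimal form of a recent theorem of Skenderi. If $G$ has no factor of real rank one, we prove more: every discrete subgroup with critical exponent greater than $\delta_*(G)$ is a lattice. This gives the exact size of the Leuzinger--Quint gap for these groups.

The proof turns orbit growth into a measure on a compact $G$-space that is invariant under a maximal split torus, and then applies the high entropy method of Einsiedler--Katok.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation and statement of the main theorem}
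Let $G$ be a connected real semisimple linear algebraic group with no compact factors. Give its symmetric space $X=G/K$ an invariant Riemannian metric, and put $o=eK$. The \emph{critical exponent} of a discrete subgroup $\Gamma<G$ is
\[
\delta(\Gamma)=\limsup_{T\to\infty}\frac1T\log\#\{\gamma\in\Gamma: d_X(o,\gamma o)\le T\}.
\]
It is at most the volume growth entropy $\hv$, with equality for lattices. Lattices are Zariski dense by Borel's theorem \cite{Bo1}. Using work of Benoist--Liang \cite{BL}, Skenderi showed that nearly maximal growth is already enough.

\begin{thm}[Skenderi \cite{Sk}]\label{sk}
There is $\epsilon(G)>0$ such that every discrete subgroup $\Gamma<G$ with $\delta(\Gamma)>\hv-\epsilon(G)$ is Zariski dense.
\end{thm}

In \cite{Sk} the best constant is found for real hyperbolic spaces of dimension at least three and for complex and quaternionic hyperbolic spaces. In higher rank it is left undetermined. There Theorem \ref{sk} also has an older competitor. If $G$ has property (T), a large enough exponent forces $\Gamma$ to be a lattice, by results of Corlette \cite{Cor}, Leuzinger \cite{Leu} and Quint \cite{Q2}. Lee--Oh \cite[Theorem 7.1]{LO} made this explicit in terms of Quint's growth indicator $\psi_\Gamma$. If $G$ has no factor of real rank one and $\Gamma$ is not a lattice, then
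\begin{equation}\label{leeoh}
\psi_\Gamma\le 2\rho-\Theta,
\end{equation}
where $\Theta$ comes from the maximal strongly orthogonal systems of roots in Oh's decay estimates \cite{Oh2}. Fr\k{a}czyk--Oh \cite{FO} showed that \eqref{leeoh} is nearly attained in one direction by Zariski dense subgroups of $\mathrm{SO}(n,2)$.

We find the optimal threshold for Zariski density in every $G$. When $G$ has no factor of real rank one, we show that it is also the optimal threshold for finite covolume.

Let $\fa\subset\fg$ be a Cartan subspace and $\Sigma$ the set of restricted roots. Let $\mathcal S$ be the set of proper subalgebras of $\fg$ that contain $\fa$. For a subalgebra $\fh\supset\fa$ put $\fh_\alpha=\fh\cap\fg_\alpha$ and
\[
\chi_\fh(v)=\frac12\sum_{\alpha\in\Sigma}(\dim\fh_\alpha)\,|\alpha(v)|\qquad(v\in\fa).
\]
These functions appear in the work of Benoist--Kobayashi \cite{BK}. There are only finitely many of them, and we define
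\[
\Psi_G=\max_{\fh\in\mathcal S}\chi_\fh,\qquad \delta_*(G)=\max_{\|v\|=1}\Psi_G(v).
\]

\begin{thm}[Theorem \ref{main2}]\label{main}
Let $G$ be a connected real semisimple linear algebraic group with no compact factors.
\begin{itemize}
\item[(a)] If a discrete subgroup $\Gamma<G$ is not Zariski dense, then $\psi_\Gamma\le\Psi_G$ on $\fa^+$, and $\delta(\Gamma)\le\delta_*(G)$.
\item[(b)] If $G$ has no simple factor of real rank one, the same bounds hold for every discrete subgroup that is not a lattice.
\item[(c)] Some discrete subgroup $\Gamma<G$ is not Zariski dense, has infinite covolume, and satisfies $\delta(\Gamma)=\delta_*(G)$.
\end{itemize}
\end{thm}

Thus the largest possible constant in Theorem \ref{sk} is $\hv-\delta_*(G)$. Our second result evaluates it. We write $m_\alpha=\dim\fg_\alpha$ and use the usual coordinates $e_i$ for classical root systems.

\begin{thm}\label{values}
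If $G$ has simple factors $G_i$, with symmetric spaces $X_i$, then
\[
\hv^2-\delta_*(G)^2=\min_i\big(h_{\mathrm{vol}}(X_i)^2-\delta_*(G_i)^2\big).
\]
For simple $G$ the value of $\delta_*(G)$ is as follows.
\begin{itemize}
\item[(i)] Let $X=\mathbb H^n_{\mathbb F}$ with $n\ge2$ and $d=\dim_\R\mathbb F\in\{1,2,4,8\}$, normalized to have maximal curvature $-1$. Then $\delta_*(G)=dn-2$, except that $\delta_*(G)=1/2$ for $\mathbb H^2_\R$.
\item[(ii)] Let $\Sigma$ have type $A_{n-1}$, $n\ge3$, and multiplicity $m$. Then
\[
\delta_*(G)=\Big\|2\rho-\frac m2\sum_{i\le n/2}(e_i-e_{n+1-i})\Big\|.
\]
\item[(iii)] Let $\Sigma$ have type $B_r$, $C_r$, $BC_r$ with $r\ge2$, or $D_r$ with $r\ge4$. Put $m=m_{e_1-e_2}$ and $s=m_{e_1}+2m_{2e_1}$. If $r=2$, choose coordinates with $s\ge 3m/2$, which is always possible since $B_2\simeq C_2$. Then $\delta_*(G)=\|2\rho-\xi\|$, where
\[
\xi=m(e_1+\dots+e_{r-1})+\min(m,s/2)\,e_r .
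\]
The only exceptions are $\mathfrak{so}^*(12)$ and $\mathfrak e_{7(-25)}$, for which $\xi=(m+1)e_1+e_2+e_3$.
\item[(iv)] In the remaining cases $(\delta_*(G)/\hv)^2$ is given below. The first five columns cover both the split and the complex group.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{ccccc|ccc}
G_2&F_4&E_6&E_7&E_8&E_{6(2)}&E_{7(-5)}&E_{8(-24)}\\\hline
\frac7{16}&\frac{337}{624}&\frac{17}{26}&\frac{1051}{1596}&\frac{3041}{4960}&\frac{337}{624}&\frac{101}{176}&\frac{2893}{4848}
\end{array}
\]
\end{itemize}
\end{thm}

\begin{rem}
For some groups, such as $\mathrm{SL}(n,\R)$ and $\mathrm{Sp}(2n,\R)$, the bound \eqref{leeoh} already gives $\delta(\Gamma)\le\delta_*(G)$, and part (c) shows that it is optimal. In general part (b) is stronger. For split $E_8$ it lowers the bound on $\delta(\Gamma)/\hv$ given by \eqref{leeoh} from $0.974\ldots$ to $0.783\ldots$.

Part (b) also goes beyond the decay estimates that hold for all unitary representations without invariant vectors. For $\mathrm{Sp}(2n,\mathbb C)$ it corresponds to the decay rate $e^{-2\sum v_i}$, while the oscillator representation has the matrix coefficient $\prod_i(\cosh v_i)^{-1}$.
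\end{rem}

\begin{rem}
Item (i) corrects two entries of the rank one list in \cite[\S4]{Sk}. In $\mathrm{SO}(2,1)$ a cyclic parabolic group has exponent $1/2$, so the threshold is not $0$. In $\mathrm F_4^{-20}$ the threshold is $14$ rather than $11$. Indeed an octonionic line is an $8$-dimensional real hyperbolic space of curvature $-4$, so a lattice in $\mathrm{Spin}(8,1)$ has exponent $14$. It is also asked in \cite{Sk} whether a discrete subgroup of the minimal parabolic subgroup of $\mathrm F_4^{-20}$ can have exponent $11$. Proposition \ref{examples} gives one.
\end{rem}

\begin{rem}
The rank hypothesis in (b) cannot be dropped, even under property (T). Corlette \cite[Theorem 6.1]{Cor} found subgroups of $\mathrm{Sp}(n,1)$ of infinite covolume and exponent greater than $4n-2$. We do not determine the optimal gap for finite covolume in rank one. Nor do we claim that $\psi_\Gamma\le\Psi_G$ is sharp in every direction of $\fa^+$.
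\end{rem}

\subsection{Brief sketch of the proof}
In cases (a) and (b), $\Gamma$ fixes a point in a compact $G$-space $Z$ that has no $G$-invariant probability measure. Given $v\in\fa^+$, we use mutual information to define numbers $J_{\pm v}(\mu)$. They measure how far a measure $\mu$ on $Z$ is from being invariant under the two horospherical subgroups of $\exp v$. Orbit segments in $G/\Gamma$ that return to a compact set yield an $A$-invariant measure with
\[
J_{\pm v}(\mu)\le2\rho(v)-\psi_\Gamma(v).
\]
On the other hand, along horospherical orbits an ergodic $A$-invariant measure is confined to the directions of some $\fh\in\mathcal S$. In case (a) this is elementary, and in case (b) it comes from the high entropy method. It forces $J_v(\mu)+J_{-v}(\mu)\ge2(2\rho(v)-\chi_\fh(v))$, and the two estimates give $\psi_\Gamma(v)\le\chi_\fh(v)$.

The construction of $\mu$ follows the pattern of Misiurewicz's proof of the variational principle \cite{Mi}. The high entropy method is due to Einsiedler--Katok \cite{EK1,EK2}. The closest precedent for its use here is the theorem of Fr\k{a}czyk--Lee \cite{FL} that, in higher rank, only lattices have a finite Bowen--Margulis--Sullivan measure. Solan \cite{So} relates critical exponents to leafwise measures in rank one. Averaging over $A$ on a compact $G$-space and then looking for extra invariance is a strategy from work on Zimmer's conjecture \cite{BFH,ABZ}.

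\subsection{Organization of the paper}
Section \ref{s2} fixes notation and collects facts about subalgebras and mutual information. Section \ref{s3} gives the form of the high entropy method that we need. Theorem \ref{main} is proved in section \ref{s4} and Theorem \ref{values} in section \ref{s5}.

\section{Semisimple Lie groups and mutual information}\label{s2}
\subsection{Basic structure theory}
Our reference is \cite{Kn}. Let $A=\exp\fa$, let $W$ be the Weyl group, let $\Sigma^+$ be a positive system with closed chamber $\fa^+$, and put $\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha$. We identify $\fa$ with $\fa^*$ by the metric, so that $\hv=2\|\rho\|$. Since $G$ has no compact factors, the root spaces generate $\fg$.

Let $\kappa:G\to\fa^+$ be the Cartan projection, $|g|=\|\kappa(g)\|=d_X(o,go)$, and $B_r=\{g:|g|\le r\}$. We have $\|\kappa(g_1gg_2)-\kappa(g)\|\le|g_1|+|g_2|$. In Cartan coordinates, Haar measure has density $\prod_{\alpha\in\Sigma^+}(\sinh\alpha)^{m_\alpha}\le e^{2\rho}$.

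The \emph{growth indicator} \cite{Q1} of a discrete subgroup $\Gamma$ is
\[
\psi_\Gamma(v)=\|v\|\inf_{\mathcal C\ni v}\inf\Big\{t\in\R:\sum_{\kappa(\gamma)\in\mathcal C}e^{-t|\gamma|}<\infty\Big\},
\]
where $\mathcal C$ runs over open cones. Covering $\fa^+$ by finitely many cones shows that $\psi_\Gamma\le\Psi_G$ implies $\delta(\Gamma)\le\delta_*(G)$.

For $v\ne0$ we put $U_v=\exp\bigoplus_{\alpha(v)>0}\fg_\alpha$. For $\alpha\in\Sigma$ we put $U_{[\alpha]}=\exp\bigoplus_{t>0}\fg_{t\alpha}$.

\begin{fact}\label{proj}
Let $V$ be a finite dimensional real representation of $G$. Every $A$-invariant ergodic probability measure on $\mathbb P(V)$, or on a Grassmannian of $V$, is a point mass at an $A$-fixed point. Indeed, for generic $b\in A$ every forward $b$-orbit converges to an $A$-fixed point, and Poincar\'e recurrence applies.
\end{fact}

\subsection{Maximal subalgebras}\label{maxsub}
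A maximal proper subalgebra of $\fg$ is either parabolic or reductive in $\fg$ \cite[VIII, \S10]{Bou}. This applies to the maximal elements of $\mathcal S$.

Let $\fh\supset\fa$ be reductive in $\fg$. Then $\Sigma_\fh=\{\alpha:\fh_\alpha\ne0\}$ is the restricted root system of $[\fh,\fh]$, and its reflections preserve the function $\alpha\mapsto\dim\fh_\alpha$. Let $\rho_\fh$ be the half-sum, with these multiplicities, of a positive system of $\Sigma_\fh$. Then $\chi_\fh(v)$ is the maximum of $2\rho_\fh(v)$ over all positive systems. Hence
\begin{equation}\label{red}
\max_{\|v\|=1}\chi_\fh(v)=2\|\rho_\fh\|.
\end{equation}

Let $\fq$ be parabolic, with Levi subalgebra $\fl\supset\fa$. Then $\chi_\fq=\frac12(\chi_\fg+\chi_\fl)$. Writing $\rho_\fl^+$ for the dominant $W$-conjugate of $\rho_\fl$, we get
\begin{equation}\label{par}
\max_{\|v\|=1}\chi_\fq(v)=\|\rho+\rho_\fl^+\|.
\end{equation}
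So $\delta_*(G)$ is the largest of the numbers \eqref{red} and \eqref{par} for $\fh,\fq\in\mathcal S$.

\subsection{Some ingredients from information theory}
Let $D(\cdot\|\cdot)$ denote relative entropy. For random variables $\xi,\eta$ with values in Polish spaces, the \emph{mutual information} is $I(\xi;\eta)=D(P_{\xi,\eta}\|P_\xi\otimes P_\eta)$. Besides the chain rule and the data processing inequality, we use the following standard facts \cite{Gr}.
\begin{itemize}
\item[(I1)] $I(\xi;\eta)$ is lower semicontinuous under weak convergence of the joint law.
\item[(I2)] If $\zeta$ is independent of $\xi$, then $I(\xi;\eta)\le I(\xi;\eta\mid\zeta)$. If moreover $\zeta$ takes two values, then $I(\xi;\eta\mid\zeta)\le I(\xi;\eta)+\log2$.
\item[(I3)] $I(\xi;\eta)=\mathbb E\,D(P_{\eta|\xi}\|P_\eta)\le\mathbb E\,D(P_{\eta|\xi}\|\nu)$ for every probability measure $\nu$.
\item[(I4)] If $\nu(E)=1$, then $D(\nu\|\nu')\ge-\log\nu'(E)$.
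\end{itemize}

\section{Background on the work of Einsiedler--Katok}\label{s3}
The following notion records what we need to know about an invariant measure.

\begin{defn}
A probability measure on a $G$-space is \emph{confined by} $\fh\in\mathcal S$ if for every $v\neq0$ there is a conull set $Y'$ such that
\[
u\in U_v,\quad y\in Y',\quad uy\in Y'\quad\Longrightarrow\quad\log u\in\fh .
\]
\end{defn}

In the rest of this section, $Y$ is a compact metrizable $G$-space on which unipotent subgroups act freely, and $\mu$ is an $A$-invariant ergodic probability measure on $Y$. We prove the following.

\begin{prop}\label{dich}
If $G$ has no factor of real rank one, then $\mu$ is either $G$-invariant or confined by some $\fh\in\mathcal S$.
\end{prop}

Lemmas \ref{prod}--\ref{comm} below, and the ideas of their proofs, are due to Einsiedler--Katok \cite{EK1,EK2} and Lindenstrauss \cite{Lin}; see also \cite[\S\S8--9]{EL1}. They are often stated for homogeneous spaces, so we include proofs.

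For a connected unipotent subgroup $U$, let $\mu_y^U$ be the leafwise measures of $\mu$. They are Radon measures on $U$, defined up to a scalar and measurable in $y$, which describe the conditional measures of $\mu$ on bounded pieces of $U$-orbits. They exist in this generality and have the following properties; see \cite[\S6 and Lemma 7.16]{EL1} and \cite[\S2]{EL2}.
\begin{itemize}
\item[(L1)] There is a conull set on which $e\in\supp\mu_y^U$, and such that $\mu_y^U\propto\mu_{uy}^Uu$ whenever $y$ and $uy$ both belong to it.
\item[(L2)] If $b\in A$ normalizes $U$, then $\mu_{by}^U\propto b\mu_y^Ub^{-1}$ for a.e.\ $y$.
\item[(L3)] A Borel set $E$ is conull if and only if, for a.e.\ $y$, we have $uy\in E$ for $\mu_y^U$-a.e.\ $u$.
\item[(L4)] Let $T<U$ be closed and connected. For a.e.\ $y$, the conditional measures of $\mu_y^U$ on the cosets $Tu$ are proportional to $\mu_{uy}^Tu$. The measure $\mu$ is $T$-invariant if and only if a.e.\ $\mu_y^U$ is left $T$-invariant.
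\end{itemize}
For measures $\nu,\nu'$ on $G$, we write $\nu\cdot\nu'$ for the image of $\nu\times\nu'$ under multiplication.

\begin{lem}\label{prod}
Let $U=T\ltimes V$ be a connected unipotent group. Suppose that $b\in A$ centralizes $T$, and normalizes and contracts $V$. Then $\mu_y^U\propto\mu_y^T\cdot\mu_y^V$ for a.e.\ $y$.
\end{lem}
\begin{proof}
By Lusin's theorem there are increasing compact sets $F_k$, with $\mu(F_k)\to1$, on which $y\mapsto\mu_y^T$ is continuous and (L1) holds for $T$. By (L2) and the ergodic theorem, a.e.\ $y$ has two properties: the class of $\mu^T_{b^ny}$ is independent of $n$, and for large $k$ the forward $b$-orbit of $y$ lies in $F_k$ with frequency greater than $1/2$.

Suppose that $y$ and $uy$ both have these properties, where $u=tx$ with $t\in T$ and $x\in V$. Along a subsequence, $b^ny$ and $b^nuy$ lie in a common $F_k$ and converge to points $z$ and $tz$. Therefore
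\[
\mu_y^T\propto\mu_z^T\propto\mu_{tz}^Tt\propto\mu_{uy}^Tt .
\]
By (L3) and (L4), the conditional measure of $\mu_y^U$ on almost every coset $Tx$ is thus proportional to $\mu_y^Tx$. So $\mu_y^U\propto\mu_y^T\cdot\nu_y$ for a Radon measure $\nu_y$ on $V$, unique up to a scalar.

Now let $u=tx$ be $\mu_y^U$-typical. Property (L1) for $U$ gives $\nu_{uy}\propto t\nu_yu^{-1}$. Property (L4) for the coset $Vu=tV$ gives $\mu_{uy}^Vu\propto t\nu_y$. Hence $\nu_{uy}\propto\mu^V_{uy}$, and (L3) finishes the proof.
\end{proof}

\begin{lem}\label{zar}
For a.e.\ $y$, the Zariski closure of $\supp\mu_y^{U_{[\alpha]}}$ is a connected subgroup $P_{[\alpha]}$ that is independent of $y$ and normalized by $A$.
\end{lem}
\begin{proof}
Write $U=U_{[\alpha]}$. For each $k$, consider the polynomials of degree at most $k$ on $\Lie U$ that vanish on $\log\supp\mu_y^U$. By (L2), this defines an $A$-equivariant measurable map from $Y$ to a Grassmannian. By Fact \ref{proj} it is a.e.\ constant, with $A$-fixed value. So the Zariski closure is a fixed $A$-invariant set $P\ni e$.

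By (L1) and (L3), $Pu=P$ for $\mu_y^U$-a.e.\ $u$. The algebraic group $\{u:Pu=P\}$ therefore contains $P$, and it lies in $P$ because $e\in P$. Finally, algebraic subgroups of $U$ are connected.
\end{proof}

Put $\fp_\alpha=\fg_\alpha\cap\Lie P_{[\alpha]}$ for $\alpha\in\Sigma$, and $\fp_\alpha=0$ for other nonzero $\alpha$.

\begin{lem}\label{comm}
If $\alpha,\beta\in\Sigma$ are linearly independent, then $\mu$ is invariant under $\exp[\fp_\alpha,\fp_\beta]$, and $[\fp_\alpha,\fp_\beta]\subset\fp_{\alpha+\beta}$.
\end{lem}
\begin{proof}
Let $C$ be the unipotent group whose roots are those in $\R_{>0}\alpha+\R_{>0}\beta$. Let $U=U_{[\alpha]}U_{[\beta]}C$, so that $U/C\cong U_{[\alpha]}\times U_{[\beta]}$. Let $\sigma,\sigma',\nu$ be the leafwise measures at a typical point $y$ for $U_{[\alpha]}$, $U_{[\beta]}$ and $C$. Apply Lemma \ref{prod} with elements of $\exp\ker\alpha$ and $\exp\ker\beta$, in both orders. This gives
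\[
\sigma\cdot\sigma'\cdot\nu=c\,\sigma'\cdot\sigma\cdot\nu
\]
for some $c>0$. Disintegrating over $U/C$, we get $st\nu=c\,ts\nu$ for $\sigma\times\sigma'$-a.e.\ $(s,t)$. By continuity this holds on $\supp\sigma\times\supp\sigma'$, and the point $(e,e)$ shows that $c=1$. So the commutators $s^{-1}t^{-1}st$ lie in the closed group $I_y=\{g\in C:g\mu_y^C=\mu_y^C\}$.

By (L2) and Fact \ref{proj}, the identity component of $I_y$ is a.e.\ a fixed group $I$ normalized by $A$. Let $f(y)=\inf\{\|\log g\|:g\in I_y\smallsetminus I\}\in(0,\infty]$, and let $b\in A$ contract $C$. Where $f(y)$ is finite we have $f(b^ny)\to0$. By Poincar\'e recurrence, $I_y=I$ almost everywhere.

Since $I$ is Zariski closed, it contains all commutators of $P_{[\alpha]}$ with $P_{[\beta]}$. Hence $[\fp_\alpha,\fp_\beta]\subset\Lie I$, and $\mu$ is $I$-invariant by (L4). By (L4) again, the leafwise measures for $U_{[\alpha+\beta]}$ are left invariant under $\exp[\fp_\alpha,\fp_\beta]$. Their supports contain $e$, so they contain this set.
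\end{proof}

\begin{proof}[Proof of Proposition \ref{dich}]
Let $\fh$ be the subalgebra generated by $\fa$ and the spaces $\fp_\alpha$.

Suppose first that $\fh\ne\fg$. The roots of $U_v$ span a pointed polyhedral cone, and each extreme ray of such a cone is cut out by a supporting hyperplane. So we can remove one ray at a time by Lemma \ref{prod}. This writes $\mu_y^{U_v}$ as a product of the measures $\mu_y^{U_{[\alpha]}}$ with $\alpha(v)>0$. It is therefore supported on $\exp(\fh\cap\Lie U_v)$. By (L1), $\mu$ is confined by $\fh$.

Now suppose that $\fh=\fg$. The subalgebra generated by the $\fp_\alpha$ is normalized by $\fa$, so it contains every root space and equals $\fg$. We show that $\mu$ is invariant under each simple factor, so we may assume that $\fg$ is simple. For $\gamma\neq0$ let $\fj_\gamma\subset\fp_\gamma$ be the sum of the spaces $[\fp_\alpha,\fp_\beta]$ with $\alpha,\beta$ independent and $\alpha+\beta=\gamma$. Put
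\[
\fj_0=\sum_{\gamma\ne0}[\fj_\gamma,\fp_{-\gamma}],\qquad \fj=\fj_0\oplus\bigoplus_{\gamma\ne0}\fj_\gamma .
\]
We claim that every $\fp_\lambda$ normalizes $\fj$.

Let $\gamma\ne0$. If $\lambda\notin\R\gamma$ or $\lambda=-\gamma$, then $[\fp_\lambda,\fj_\gamma]\subset\fj$ by definition. Otherwise write $\gamma=\alpha+\beta$ as above. The Jacobi identity and Lemma \ref{comm} give
\[
[\fp_\lambda,[\fp_\alpha,\fp_\beta]]\subset[\fp_{\lambda+\alpha},\fp_\beta]+[\fp_\alpha,\fp_{\lambda+\beta}]\subset\fj_{\lambda+\gamma}.
\]
In the same way $[\fp_\lambda,[\fp_\varepsilon,\fp_{-\varepsilon}]]\subset\fj_\lambda$ whenever $\varepsilon\notin\R\lambda$. This handles $[\fp_\lambda,[\fj_\gamma,\fp_{-\gamma}]]$ for $\gamma\notin\R\lambda$. It also handles $\gamma\in\R\lambda$, because
\[
[[\fp_\alpha,\fp_\beta],\fp_{-\gamma}]\subset[\fp_\alpha,\fp_{-\alpha}]+[\fp_\beta,\fp_{-\beta}]
\]
and then $\alpha,\beta\notin\R\lambda$. The claim follows, so $\fj$ is an ideal of $\fg$.

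If $\fj=0$, then for each line $\ell\subset\fa^*$ the spaces $\fp_\alpha$ with $\alpha\in\ell$ generate an ideal. One of these ideals is $\fg$, which is impossible in rank at least two. So $\fj=\fg$ and $\fj_\gamma=\fg_\gamma$ for all $\gamma\in\Sigma$. By Lemma \ref{comm}, the Lie algebra of the stabilizer of $\mu$ contains every root space. Hence $\mu$ is $G$-invariant.
\end{proof}

\section{Establishing the main theorem}\label{s4}
\subsection{An information functional}
Fix $v\ne0$ and put $a=\exp v$. Let $u_0,u_1,\dots$ be independent and uniformly distributed in a compact neighborhood of $e$ in $U_v$. Define
\[
w_k=u_k\,(a^{-1}u_{k+1}a)\,(a^{-2}u_{k+2}a^2)\cdots .
\]
The factors tend to $e$ exponentially fast, so the product converges and lies in a fixed compact set $C\subset U_v$. The pairs $(u_k,w_k)$ all have the same law. The law of $w_0$ has bounded density, since $w_0$ is $u_0$ times an independent element. Moreover
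\begin{equation}\label{selfsim}
w_0=g_k\,a^{-k}w_ka^k,\quad\text{where $g_k\in U_v$ depends only on $u_0,\dots,u_{k-1}$.}
\end{equation}
Let $\mu$ be a probability measure on a compact metrizable $G$-space, and let $y$ have law $\mu$ and be independent of the $u_i$. Define
\[
J_v(\mu)=I(u_0;w_0y).
\]
By (I1), $J_v$ is lower semicontinuous. By (I2), $J_v(\int\mu_t\,dt)\le\int J_v(\mu_t)\,dt$ for any average of probability measures.

\begin{lem}\label{J}
\begin{itemize}
\item[(a)] For every $\mu$ and $n$, we have
\[
\sum_{k=0}^{n-1}J_v(a^k\mu)=I(u_0,\dots,u_{n-1};w_0y).
\]
\item[(b)] $J_v$ is concave on the set of $A$-invariant measures.
\item[(c)] If $\mu$ is $A$-invariant and confined by $\fh$, then
\[
J_v(\mu)\ge\sum_{\alpha(v)>0}(m_\alpha-\dim\fh_\alpha)\,\alpha(v).
\]
\end{itemize}
\end{lem}
\begin{proof}
(a) By the chain rule, the right side is $\sum_kI(u_k;w_0y\mid u_0,\dots,u_{k-1})$. Given $u_0,\dots,u_{k-1}$, the points $w_0y$ and $w_ka^ky$ determine each other, by \eqref{selfsim}. The pair $(u_k,w_ka^ky)$ is independent of $u_0,\dots,u_{k-1}$. So the $k$th term is $J_v(a^k\mu)$.

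(b) Let $\mu=t\mu_1+(1-t)\mu_2$ with $\mu_1,\mu_2$ invariant. By (a) and (I2),
\[
nJ_v(\mu)\ge tnJ_v(\mu_1)+(1-t)nJ_v(\mu_2)-\log2 .
\]
Divide by $n$ and let $n\to\infty$.

(c) Let $L=\exp(\fh\cap\Lie U_v)$, and let $\theta$ be the sum in the statement. We may take the set $Y'$ in the definition of confinement to be $\sigma$-compact. If $uy=u'y'$ with $y,y'\in Y'$ and $u,u'\in U_v$, then $uL=u'L$. So $uy\mapsto uL$ is a well-defined map on $U_vY'$. It is Borel because its graph is $\sigma$-compact. Thus $w_0L$ is a function of $w_0y$, and (a) gives
\[
nJ_v(\mu)\ge I(u_0,\dots,u_{n-1};w_0L).
\]
The law of $w_0L$ has bounded density for the invariant measure of $U_v/L$. Given $u_0,\dots,u_{n-1}$, the coset $w_0L$ lies in $g_na^{-n}Ca^nL$, which has measure $O(e^{-n\theta})$. By (I3) and (I4), $nJ_v(\mu)\ge n\theta-O(1)$. Let $n\to\infty$.
\end{proof}

\subsection{From orbit growth to invariant measures}
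Let $\Gamma<G$ be discrete, and let $\Omega_r$ be the image of $B_r$ in $G/\Gamma$. Fix a unit vector $v\in\fa^+$ with $\psi_\Gamma(v)>0$, and put $\Delta=2\rho(v)-\psi_\Gamma(v)$.

\begin{lem}\label{return}
Along some sequence $n\to\infty$ there are $v_n\in\fa^+$ such that $v_n=nv+o(n)$ and
\[
\vol\big(\Omega_1\cap\exp(-v_n)\Omega_1\big)\ge e^{-n\Delta-o(n)} .
\]
\end{lem}
\begin{proof}
Let $\eta>0$. By the definition of $\psi_\Gamma$, for infinitely many $n$ at least $e^{n(\psi_\Gamma(v)-2\eta)}$ elements $\gamma\in\Gamma$ satisfy $\|\kappa(\gamma)-nv\|\le\eta n+1$. For these $\gamma$, the set $B_1\gamma B_1$ lies in
\[
F=\{g:\|\kappa(g)-nv\|\le\eta n+3\}.
\]
The function $f(g)=\vol(\Omega_1\cap g^{-1}\Omega_1)$ is bi-$K$-invariant. With $k=\#(\Gamma\cap B_2)$, we have
\[
k^2f(g)\ge\sum_{\gamma\in\Gamma}\vol(B_1\cap g^{-1}B_1\gamma).
\]
Integrating over $F$ gives $k^2\int_Ff\ge\vol(B_1)^2e^{n(\psi_\Gamma(v)-2\eta)}$. For large $n$ we have $\vol(F)\le e^{2n\rho(v)+O(\eta n)}$. Hence $f(g)\ge e^{-n\Delta-O(\eta n)}$ for some $g\in F$. Take $v_n=\kappa(g)$, and let $\eta\to0$ slowly.
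\end{proof}

\begin{prop}\label{var}
If $\Gamma$ fixes a point $z_0$ of a compact metrizable $G$-space $Z$, then some $A$-invariant probability measure $\mu$ on $Z$ satisfies $J_v(\mu)\le\Delta$ and $J_{-v}(\mu)\le\Delta$.
\end{prop}
\begin{proof}
Let $\pi:G/\Gamma\to Z$ be the map $g\Gamma\mapsto gz_0$. Let $\lambda_n$ be normalized Haar measure on the set in Lemma \ref{return}. Choose $r_n\to\infty$ with $\|v_n-nv\|\le r_n=o(n)$.

Let $b\in A\cap B_{r_n}$. Both $b\lambda_n$ and $a^nb\lambda_n$ are supported in $\Omega_{2r_n+1}$ and have density at most $e^{n\Delta+o(n)}$. Let $x$ have law $b\lambda_n$ and be independent of the $u_i$. Apply (I3) with $\nu$ equal to normalized Haar measure on $\Omega_{2r_n+R}$, where $R$ is a constant with $C\subset B_{R-1}$. This set has volume $e^{o(n)}$, so
\[
I(u_0,\dots,u_{n-1};w_0\pi(x))\le I(w_0;w_0x)\le n\Delta+o(n).
\]
We now use Lemma \ref{J}(a) and $J_v\ge0$. We then repeat the argument for $-v$, starting from $a^nb\lambda_n$. This gives, uniformly in $b$,
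\[
\sum_{k=1}^{n-1}J_{\pm v}(a^kb\,\pi_*\lambda_n)\le n\Delta+o(n).
\]
Let $\mu_n$ be the average of $a^kb\,\pi_*\lambda_n$ over $1\le k\le n-1$ and $b\in A\cap B_{r_n}$. By convexity, $J_{\pm v}(\mu_n)\le\Delta+o(1)$. Since $r_n\to\infty$, any weak limit $\mu$ of the $\mu_n$ is $A$-invariant. Lower semicontinuity gives $J_{\pm v}(\mu)\le\Delta$.
\end{proof}

Property (T) is used only in the next lemma.

\begin{lem}\label{space}
Suppose that $G$ has property (T) and $\Gamma$ is not a lattice. Then $\Gamma$ fixes a point in a compact metrizable $G$-space with no $G$-invariant probability measure.
\end{lem}
\begin{proof}
Fix $R>\hv$. Let $P$ be the Markov operator on $X$ with kernel proportional to $e^{-Rd_X(x,x')}$. The representation $L^2(\Gamma\backslash G)$ has no nonzero invariant vectors, hence no almost invariant vectors. So $P$ has norm less than some $t<1$ on $L^2(\Gamma\backslash X)$ \cite[Proposition G.4.2]{BdV}.

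Take $0\ne\phi\in L^2(\Gamma\backslash X)$ with $\phi\ge0$, and put $F=P\sum_{k\ge0}t^{-k}P^k\phi$. Then $F$ is positive and $\Gamma$-invariant, and $PF\le tF$. By the form of the kernel, $F$ is finite everywhere and $\log F$ is $R$-Lipschitz.

Let $Z$ be the space of $R$-Lipschitz functions $f$ on $X$, modulo constants, such that $Pf\le f+\log t$. With locally uniform convergence, $Z$ is a compact metrizable $G$-space. By Jensen's inequality it contains the $\Gamma$-fixed point $\log F$.

Suppose that $\nu$ is a $G$-invariant probability measure on $Z$. Then the map $g\mapsto\int(f(go)-f(o))\,d\nu(f)$ is a continuous homomorphism $G\to\R$, so it vanishes. Hence $\int(Pf(o)-f(o))\,d\nu(f)=0$. This contradicts $\log t<0$.
\end{proof}

\subsection{Subgroups that attain the threshold}
\begin{lem}\label{count}
Let $\Gamma$ be a lattice in a closed subgroup $H<G$. Then
\[
\delta(\Gamma)\ge\limsup_{T\to\infty}\frac1T\log\vol_H(H\cap B_T).
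\]
\end{lem}
\begin{proof}
Choose a compact set $C\subset H$ whose image in $H/\Gamma$ has more than half of the total volume. Then $\sum_\gamma\vol_H(hC\cap C\gamma)\ge c$ for some $c>0$ and all $h\in H$. Integrating over $H\cap B_T$ gives
\[
c\vol_H(H\cap B_T)\le\vol_H(C)^2\,\#(\Gamma\cap C^{-1}B_TC).\qedhere
\]
\end{proof}

\begin{prop}\label{examples}
Let $\fh\in\mathcal S$ be parabolic or reductive in $\fg$. Then some discrete subgroup $\Gamma<G$ normalizes $\fh$ and satisfies $\delta(\Gamma)\ge\max_{\|v\|=1}\chi_\fh(v)$.
\end{prop}
\begin{proof}
Suppose that $\fh$ is reductive. The connected group $H$ with Lie algebra $[\fh,\fh]$ is closed and contains a lattice \cite{Bo2}. By the Cartan decomposition of $H$, the volume of $H\cap B_T$ grows with exponent at least $2\|\rho_\fh\|$. Apply Lemma \ref{count} and \eqref{red}.

Now let $\fh=\fq$ be parabolic, with Levi subalgebra $\fl$. Let $Q=M_QA_QN_Q$ be the Langlands decomposition and $H=(M_QN_Q)^\circ$. The adjoint group of $G$ has a $\mathbb Q$-form whose $\mathbb Q$-rank equals its real rank; see \cite[Proposition 1.4.2]{Oh1} or \cite{Mor}. After a conjugation, $Q$ and its real split characters are defined over $\mathbb Q$. So $H$ contains a lattice $\Gamma$, by Borel--Harish-Chandra \cite{BHC}. In particular $H$ is unimodular. By Lemma \ref{count} and \eqref{par}, it is enough to show that $\vol_H(H\cap B_T)$ grows with exponent at least $\|\rho+\rho_\fl^+\|$.

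Conjugate $\fq$ by $W$ so that $\rho_\fl$ is dominant. Then $\rho_\fl$ is the half-sum of $\Sigma_\fl\cap\Sigma^+$. Let $\Sigma_0$ be the set of roots orthogonal to $\rho_\fl$. It is disjoint from $\Sigma_\fl$, so the roots of $\fq$ in $\Sigma_0$ form a positive system of $\Sigma_0$. Conjugating by reflections in $\Sigma_0$, we may assume that this system is $\Sigma_0\cap\Sigma^+$. Let $\rho_0$ be its half-sum and $N_0<H$ its unipotent group. Write
\[
\rho+\rho_\fl=\rho_0+v',\qquad v'=(\rho-\rho_0)+\rho_\fl .
\]
The vector $v'$ is dominant and orthogonal to $\Sigma_0$.

We claim that $v'\in\Lie H$. Note that $\fa\cap\Lie H$ is the span of $\Sigma_\fl$. Let $w_\fl$ be the longest element of the Weyl group of $\fl$. The map $-w_\fl$ fixes $\rho_\fl$. It therefore fixes $\rho-\rho_0$, which is the half-sum of the roots that are positive on $\rho_\fl$. Since $-w_\fl$ acts by $-1$ on $\Sigma_\fl^\perp$, the claim follows.

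Let $V^\pm<H$ be the unipotent groups of the roots $\alpha$ of $\fq$ with $\pm\langle\alpha,\rho_\fl\rangle>0$. Let $D$ be the identity component of the centralizer of $A$ in $H$. Multiplication is an open embedding $V^-\times N_0\times D\times V^+\to H$. In these coordinates, Haar measure is
\[
\det(\mathrm{Ad}(g)|_{\Lie V^+})\,dx^-\,dn\,dg\,dx^+
\]
by \cite[Theorem 8.32]{Kn}. Since $H$ is unimodular, $\mathrm{ad}\,v'$ has trace zero on $\fq$. Its trace on $\Lie V^+$ is therefore $\chi_\fq(v')=\langle\rho+\rho_\fl,v'\rangle=\|v'\|^2$.

Let $x^-,n,g,x^+$ range over fixed compact neighborhoods of $e$ in the four factors, and consider the elements
\[
x^-\cdot\big(e^{t\rho_0/2}\,n\,e^{-t\rho_0/2}\big)\cdot\big(e^{tv'}g\big)\cdot x^+ .
\]
They form a set of volume comparable to $e^{t\|\rho_0\|^2+t\|v'\|^2}=e^{t\|\rho+\rho_\fl\|^2}$. Since $e^{tv'}$ commutes with $n$, each of them equals
\[
x^-\,e^{t(v'+\rho_0)/2}\,n\,e^{t(v'-\rho_0)/2}\,g\,x^+ .
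\]
As $\|v'\pm\rho_0\|=\|\rho+\rho_\fl\|$, they all lie in $B_T$ with $T=t\|\rho+\rho_\fl\|+O(1)$. This gives the required growth.
\end{proof}

\subsection{Proof of the main theorem}
\begin{thm}[Theorem \ref{main}]\label{main2}
Let $\Gamma<G$ be discrete. Assume either \textup{(a)} that $\Gamma$ is not Zariski dense, or \textup{(b)} that $G$ has no factor of real rank one and $\Gamma$ is not a lattice. Then $\psi_\Gamma\le\Psi_G$ and $\delta(\Gamma)\le\delta_*(G)$. Moreover, \textup{(c)} the value $\delta_*(G)$ is attained by a discrete subgroup of infinite covolume that is not Zariski dense.
\end{thm}
\begin{proof}
Fix a unit vector $v\in\fa^+$. We may assume that $\psi_\Gamma(v)>0$. In each case we find a compact metrizable $G$-space $Y$ with two properties:
\begin{itemize}
\item[(1)] some $A$-invariant probability measure $\mu$ on $Y$ has $J_{\pm v}(\mu)\le2\rho(v)-\psi_\Gamma(v)$;
\item[(2)] every $A$-invariant ergodic probability measure on $Y$ is confined by an element of $\mathcal S$.
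\end{itemize}

\textbf{Case (a).} By Chevalley's theorem, $\Gamma$ fixes a line that is not fixed by $G$ in some representation of $G$. Projecting to a complement of the $G$-invariant vectors, we get a representation $V$ in which $\Gamma$ fixes a line and $G$ fixes none. Let $Y=\mathbb P(V)$. Property (1) is Proposition \ref{var}. By Fact \ref{proj}, an ergodic measure is the point mass at an $A$-fixed point $z$. The stabilizer $G_z$ is a proper subgroup containing $A$, so $\Lie G_z\in\mathcal S$. Its intersections with unipotent groups are algebraic, hence connected. So the point mass is confined by $\Lie G_z$.

\textbf{Case (b).} Here $G$ has property (T). Let $Z$ be given by Lemma \ref{space}, let $\Lambda<G$ be a cocompact lattice, and put $Y=Z\times G/\Lambda$. Since $\Lambda$ contains no nontrivial unipotent element, unipotent subgroups act freely on $Y$. There is no $G$-invariant probability measure on $Y$, so (2) follows from Proposition \ref{dich}. For (1), multiply the measure of Proposition \ref{var} by Haar measure on $G/\Lambda$. This does not change $J_{\pm v}$. Indeed, if $x\in G/\Lambda$ is Haar distributed, then $w_0x$ is independent of the $u_i$ and of the $Z$-coordinate.

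In both cases, $J_v+J_{-v}$ is lower semicontinuous and concave on the compact convex set of $A$-invariant probability measures on $Y$. Its minimizers form a nonempty compact face, so one of them, say $\mu'$, is ergodic. By (2), $\mu'$ is confined by some $\fh\in\mathcal S$. Now Lemma \ref{J}(c) and (1) give
\[
2\big(2\rho(v)-\chi_\fh(v)\big)\le J_v(\mu')+J_{-v}(\mu')\le2\big(2\rho(v)-\psi_\Gamma(v)\big).
\]
Hence $\psi_\Gamma(v)\le\chi_\fh(v)\le\Psi_G(v)$.

For (c), apply Proposition \ref{examples} to a maximal $\fh\in\mathcal S$ that realizes $\delta_*(G)$. An ideal containing $\fa$ equals $\fg$, so $\fh$ is not an ideal, and the resulting group $\Gamma$ is not Zariski dense. Then $\delta(\Gamma)=\delta_*(G)$ by (a), and $\Gamma$ has infinite covolume by Borel's density theorem.
\end{proof}

\section{Computing the threshold}\label{s5}
We prove Theorem \ref{values}. Each $\fh\in\mathcal S$ misses part of a root space of some simple factor $\fg_i$. Then $\chi_\fh$ is at most the function attached to $(\fh\cap\fg_i)\oplus\bigoplus_{j\ne i}\fg_j\in\mathcal S$. This gives the formula for products, and from now on $\fg$ is simple. We use the tables of restricted roots and multiplicities in \cite{Kn}.

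Below, $\fh\in\mathcal S$ is reductive in $\fg$, and we put $d_\alpha=\dim\fh_\alpha$ and $k_\alpha=m_\alpha-d_\alpha$. We may ignore $\fh$ if $\Sigma_\fh$ does not span $\fa$, or if $\chi_\fh\le\frac12\chi_\fg$. In both cases $\chi_\fh\le\chi_\fq$ for some proper parabolic $\fq$.

\begin{lem}\label{mult}
Let $\alpha,\beta$ be linearly independent roots with $\alpha+\beta\in\Sigma$.
\begin{itemize}
\item[(a)] Let $\langle\alpha,\beta\rangle<0$. If $d_\alpha>0$ then $d_{\alpha+\beta}\ge d_\beta$. If $k_\alpha>0$ then $k_{\alpha+\beta}\ge d_\beta$.
\item[(b)] If $\alpha\perp\beta$, $d_\alpha>0$ and $k_\beta=0$, then $k_{\alpha+\beta}=0$.
\item[(c)] On an irreducible simply laced subsystem of $\Sigma_\fh$ of rank at least two, $d_\gamma$ is constant. It equals $m_\gamma$ or is at most $m_\gamma/2$.
\end{itemize}
\end{lem}
\begin{proof}
Let $0\ne x\in\fg_\alpha$. By $\mathfrak{sl}_2$-theory, $\mathrm{ad}\,x:\fg_\beta\to\fg_{\alpha+\beta}$ is injective in case (a) and surjective in case (b). Take $x$ in $\fh$ or in an $\fh$-invariant complement of $\fh$. Part (c) follows from reflection invariance and (a).
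\end{proof}

\subsection{Type $A$}
If $\Sigma_\fh$ spans, then $\Sigma_\fh=\Sigma$, and $\chi_\fh\le\frac12\chi_\fg$ by Lemma \ref{mult}(c). So only parabolic subalgebras matter. A maximal one corresponds to a nonempty proper subset $I\subset\{1,\dots,n\}$, and
\[
(\chi_\fg-\chi_\fq)(v)=\frac m2\sum_{i\in I,\,j\notin I}|v_i-v_j| .
\]
Suppose that $k$ coordinates of $v$ lie above a number $t$ and $n-k$ lie below it. Then $t$ separates at least $\min(k,n-k)$ of the pairs in this sum. Indeed, if one side meets both $I$ and its complement, then every index on the other side belongs to a separated pair. Otherwise $k(n-k)$ pairs are separated.

Integrating in $t$, we see that for $v\in\fa^+$ the sum is at least $\sum_{i\le n/2}(v_i-v_{n+1-i})$. Equality holds for $I=\{\lceil n/2\rceil\}$. So on $\fa^+$ the function $\Psi_G$ is the linear form in (ii). That form is dominant, which proves (ii).

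\subsection{Types $B$, $C$, $BC$ and $D$}
Put $\tau=s/m$, so that
\[
2\rho/m=(\tau+2r-2,\dots,\tau+2,\tau).
\]
We first compare parabolic subalgebras. Let $\fl_j$ be the Levi subalgebra with a factor $A_{j-1}$ on $j$ coordinates and the full root system on the other $r-j$. Then $x^{(j)}=2\rho_{\fl_j}^+/m$ is the decreasing rearrangement of
\[
\tau,\ \tau+2,\ \dots,\ \tau+2(r-j-1)\qquad\text{and}\qquad|j+1-2i|\quad(1\le i\le j).
\]
In type $D$ this holds up to the sign of the last entry, which does not affect \eqref{par}.

If the partial sums of $x^{(1)}$ dominate those of $x^{(j)}$, then $\|\rho+\rho_{\fl_1}^+\|\ge\|\rho+\rho^+_{\fl_j}\|$, by Abel summation. Let $j\ge2$ and $t=\tau+2(r-j)$. After deleting common entries, it suffices to compare
\[
(t+2j-4,\dots,t+2,t,0)\quad\text{with}\quad(j-1,j-1,j-3,j-3,\dots).
\]
The $k$th partial sum of the first vector is $k(t+2j-3-k)$ for $k<j$, and $(j-1)(t+j-2)$ for $k=j$. That of the second is $\lfloor kj-k^2/2\rfloor$. So domination holds if $t\ge2$ or $j\ge5$.

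This leaves $j=r\le4$. For $r=2,3,4$, the difference $\|2\rho/m+x^{(1)}\|^2-\|2\rho/m+x^{(r)}\|^2$ equals
\[
3\tau^2-6,\qquad6\tau^2+12\tau-12,\qquad9\tau^2+32\tau
\]
respectively. Since $\tau\ge3/2$ when $r=2$, it is negative only if $r=3$ and $\tau<\sqrt3-1$. This happens exactly for $\mathfrak{so}^*(12)$ and $\mathfrak e_{7(-25)}$, where $s=2$ and $m=4,8$. For these two algebras the largest value of \eqref{par} comes from $\fl_3$, and $\rho+\rho_{\fl_3}^+=2\rho-(m+1,1,1)$. In all other cases it comes from
\begin{equation}\label{l1}
\rho+\rho_{\fl_1}^+=2\rho-(m,\dots,m,s/2).
\end{equation}

Next we claim that, if $\Sigma_\fh$ spans, then
\begin{equation}\label{gap}
(\chi_\fg-\chi_\fh)(v)=\sum_{\alpha\in\Sigma^+}k_\alpha|\alpha(v)|\ge m\sum_i|v_i|\qquad(v\in\fa).
\end{equation}
We use the inequality $|v_i+v_j|+|v_i-v_j|\ge|v_i|+|v_j|$ throughout. Join $i$ and $j$ if $\Sigma_\fh$ contains one of $e_i\pm e_j$. If this graph is disconnected, the missing roots give \eqref{gap}. If it is connected, then after sign changes $\Sigma_\fh$ contains all $e_i-e_j$. Since $\Sigma_\fh$ spans, it then contains all $e_i+e_j$ as well.

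Put $b=m_{e_i}$, $c=m_{2e_i}$, $b'=d_{e_i}$ and $c'=d_{2e_i}$. These do not depend on $i$. If $r=2$ and $b'=c'=0$, then \eqref{gap} holds because $s\ge m$. Otherwise $m'=d_{e_i\pm e_j}>0$ is constant, and there are four cases.
\begin{itemize}
\item $m'=m$. Lemma \ref{mult}(b) gives $c'=c$, so $b'<b$ because $\fh\ne\fg$. Lemma \ref{mult}(a) with $\alpha=e_2$ and $\beta=e_1-e_2$ gives $b-b'\ge m$.
\item $m'<m$ and $r\ge3$. Then $m-m'\ge m/2$ by Lemma \ref{mult}(c). The roots $e_i\pm e_j$ contribute at least $\frac m2(r-1)\sum|v_i|$.
\item $m'<m$, $r=2$ and $b>0$. Lemma \ref{mult}(b) forces $b'<b$, and Lemma \ref{mult}(a) gives $b-b'\ge m'$. So $(m-m')+(b-b')\ge m$.
\item $m'<m$, $r=2$ and $b=0$. Then $c=s/2\ge3m/4$. Lemma \ref{mult}(a) with $\alpha=e_1-e_2$ and $\beta=2e_2$ gives $c'\le\min(m',m-m')\le m/2$. So $(m-m')+2(c-c')\ge2c-c'\ge m$.
\end{itemize}
In each case \eqref{gap} follows.

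If $s\le2m$, then \eqref{gap} shows that \eqref{red} is at most the norm of \eqref{l1}. If $s>2m$, then $\fg$ is $\mathfrak{so}(r,q)$, $\mathfrak{su}(r,q)$ or $\mathfrak{sp}(r,q)$ with $q>r$. The subalgebra with $q-1$ in place of $q$ gives equality in \eqref{gap}. It has $2\rho_\fh=2\rho-(m,\dots,m)$, which is longer than \eqref{l1}. This proves (iii).

\subsection{Exceptional root systems}
Suppose that $\fg$ is complex and $\fh$ is maximal. The real subalgebra $\fh$ is then either complex or a real form. In the second case $\chi_\fh=\frac12\chi_\fg$. In the first case $\fh$ is given by a closed set of roots. So the complex case is the split case with all multiplicities doubled.

It remains to treat the split algebras, and those of type $F_4$ with long multiplicity $1$ and short multiplicity $m=2,4,8$. Long roots are given squared length $2$, except in $G_2$, where it is $3$. In type $F_4$ we use the usual coordinates, in which $2\rho=(6,4,2,0)+m(5,1,1,1)$. In type $E$ we describe $2\rho_\fl^+$ by its weighted Dynkin diagram, in Bourbaki's numbering.

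Each row of the table lists one maximal Levi subalgebra $\fl$. The number $R_1$ is the largest $\|\rho_{\fl'}\|^2$ among the maximal Levi subalgebras $\fl'$ of other types. The number $R_2$ bounds $\|2\rho_\fh\|^2$ when $\Sigma_\fh$ spans.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c|c|c|c}
\Sigma&\|\rho\|^2&\fl&2\rho_\fl^+&\|\rho+\rho_\fl^+\|^2&R_1&R_2\\\hline
G_2&7&\text{long }A_1&\text{highest root}&49/4&1/4&12\\
E_6&78&D_5&220202&204&35/2&72\\
E_7&399/2&E_6&2022020&1051/2&55&222\\
E_8&620&E_7&21101222&3041/2&91&800\\
F_4,\ m=1&39&B_3&(5,3,1,0)&337/4&7&84\\
F_4,\ m=2&78&C_3&(8,2,1,1)&337/2&14&156\\
F_4,\ m=4&198&C_3&(14,4,1,1)&909/2&29&312\\
F_4,\ m=8&606&C_3&(26,8,1,1)&2893/2&77&792
\end{array}
\]
In every row, $\|\rho+\rho_\fl^+\|^2$ exceeds both $(\|\rho\|+\sqrt{R_1})^2$ and $R_2$. So it equals $\delta_*(G)^2$, and dividing by $4\|\rho\|^2$ gives (iv).

We still have to justify $R_2$. In types $G_2$ and $E$, the set $\Sigma_\fh$ is a proper closed subsystem of full rank. By Borel--de Siebenthal \cite{BdS}, it lies in one of the following:
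\begin{gather*}
G_2:\ A_2,\ 2A_1;\qquad E_6:\ A_5A_1,\ 3A_2;\qquad E_7:\ D_6A_1,\ A_7,\ A_5A_2;\\
E_8:\ E_7A_1,\ D_8,\ A_8,\ E_6A_2,\ 2A_4 .
\end{gather*}
The first entry of each list gives the largest value, which is $R_2$.

In type $F_4$ the short roots form a system $D_4$. Suppose that $\Sigma_\fh$ contains all of them. Their multiplicity in $\fh$ cannot be $m$, by Lemma \ref{mult}(b). So $m\ge2$ and the multiplicity is at most $m/2$, which gives $\|2\rho_\fh\|^2\le56+36m+7m^2$.

Otherwise the short roots of $\fh$ are pairwise orthogonal up to sign, or they form a system $A_2$ or $A_3$. In the first case $\Sigma_\fh$ lies in $B_4$. In the other two, every root of $\fh$ lies in their span or is orthogonal to it, so $\Sigma_\fh$ lies in $2A_2$ or $C_3A_1$. The resulting bounds are
\[
56+24m+4m^2,\qquad8+4m^2,\qquad8+12m+10m^2 .
\]
The largest applicable bound is $R_2$.

\subsection{Real rank one}
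Here $\hv=d(n+1)-2$, and \eqref{par} equals $\hv/2$. The number \eqref{red} is the volume growth entropy of a proper totally geodesic subspace. By Wolf's classification \cite{Wo}, such a subspace either is some $\mathbb H^k_{\mathbb F'}$ with $\mathbb F'\subset\mathbb F$, or lies in an $\mathbb F$-line. The largest entropy is that of $\mathbb H^{n-1}_{\mathbb F}$, which is $dn-2$. This is at least $\hv/2$ unless $d=1$ and $n=2$. This proves (i) and completes the proof of Theorem \ref{values}. \qed

\end{document}
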